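\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\dL}{\mathrm{d}_{L^2}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bbE}{\mathbb E}

\title{Optimal character bounds and cutoff profiles\\ for the compact classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
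We bound the irreducible characters of $\SU(N)$, $\SO(N)$ and $\Sp(N)$ at an arbitrary element in terms of its trace alone. The bound is a power of the dimension and has no error term. It is an equality for the defining representation as soon as the trace is at least $N^{1-c_0}$ in modulus, for an absolute constant $c_0>0$. We deduce that the random walk driven by any conjugacy class exhibits cutoff whenever its mixing time diverges, and we compute the cutoff profile in total variation and in $L^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

A random walk whose steps are invariant under conjugation is diagonalized by the characters of the group, so its mixing is governed by the size of these characters. For symmetric groups, this approach has led from random transpositions \cite{DS81} to cutoff for all classes with a macroscopic number of fixed points \cite{OTT}. For compact Lie groups it was initiated by Rosenthal \cite{Ros}. There, to our knowledge, cutoff has been proved only for classes that move a subspace of dimension at most two, namely reflections and planar rotations. In this paper we settle the question for all conjugacy classes of the compact classical groups.

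\subsection{Main results}

Throughout, $G$ is one of the groups $\SU(N)$, $\SO(N)$, $\Sp(N)$, realized by $N\times N$ unitary matrices. Thus $N$ is even in the symplectic case. We set $\beta=2$ for $\SU(N)$, and $\beta=1$ in the other two cases, which we call \emph{real}.

\subsubsection{Bounds on characters}

An irreducible representation $\lambda$ of $G$ has dimension $d_\lambda$, character $\ch^\lambda$, and normalized character $\chi^\lambda=\ch^\lambda/d_\lambda$. For $g\in G$, set
\[
\rho(g)=\frac{|\tr g|}{N}\in[0,1],\qquad \ell(g)=\ln\frac1{\rho(g)}\in[0,\infty].
\]

\begin{theorem}\label{thm:char}
There are absolute constants $c_0>0$ and $N_0$ such that, for all $N\ge N_0$, all $g\in G$ and all irreducible representations $\lambda$ of $G$,
\[
|\chi^\lambda(g)|\le d_\lambda^{-\kappa(g)},\qquad\text{where}\quad \kappa(g)=\min\Big(\frac{\ell(g)}{\ln N},\,c_0\Big).
\]
\end{theorem}

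When $|\tr g|\ge N^{1-c_0}$, equality holds for the defining representation, so the exponent is optimal. Some cap on the exponent is necessary, since a traceless element does not annihilate every nontrivial character. We do not determine the best value of $c_0$. Theorem~\ref{thm:columns} gives a finer bound, with explicit constants, that depends on the shape of $\lambda$.

\subsubsection{Applications to mixing times}

Let $X_t$ be a product of $t$ independent uniform elements of the conjugacy class of $g$. Let $\dtv(g,t)$ be the total variation distance between the law of $X_t$ and the Haar probability measure. Let $\dL(g,t)=\|f-1\|_2$ if this law has a density $f\in L^2(G)$, and $\dL(g,t)=\infty$ otherwise.

\begin{theorem}\label{thm:profile}
Let $N\to\infty$ and $t\to\infty$, at arbitrary relative speeds. Uniformly over $g\in G$, with $z=N\rho(g)^t$,
\[
\dtv(g,t)=\erf\big(z\sqrt{\beta/8}\big)+o(1).
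\]
Moreover $\dL(g,t)^2=e^{\beta z^2}-1+o(1)$ if $z$ stays bounded, and $\dL(g,t)\to\infty$ if $z\to\infty$.
\end{theorem}

The limit is the distance between a standard Gaussian variable, real or complex, and its translate by $z$. The theorem gives the following dichotomy.

\begin{corollary}\label{cor:cutoff}
For each $N$ let $g=g_N\in G$ be non-central, and set $t_g=\ln N/\ell(g)$.
\begin{enumerate}
\item[(a)] If $t_g\to\infty$, there is cutoff at time $t_g$ in total variation and in $L^2$. That is, for $0<\varepsilon<1$, both distances tend to $0$ at time $\lceil(1+\varepsilon)t_g\rceil$, while $\dtv\to1$ and $\dL\to\infty$ at time $\lfloor(1-\varepsilon)t_g\rfloor$.
\item[(b)] If $t_g$ is bounded, there is a constant $t$ such that $\dL(g,t)\to0$.
\end{enumerate}
\end{corollary}

In total variation, the steps need not come from a single class.

\begin{theorem}\label{thm:mixture}
For each $N$ let $\xi=\xi_N$ be a random element of $G$ whose law is invariant under conjugation. Assume that $\bbE\,\ell(\xi)>0$, and that $\ell(\xi)\le K_N$ almost surely, where $K_N=o(\ln N)$. Then the random walk with steps distributed as $\xi$ exhibits total variation cutoff at time $\ln N/\bbE\,\ell(\xi)$.
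\end{theorem}

\subsection{Additional background and related results}

Rosenthal \cite{Ros} studied rotations of $\mathbb R^N$ by an angle $\theta$ in a uniformly random plane. He proved cutoff at time $\frac14N\ln N$ for $\theta=\pi$, and conjectured cutoff for every fixed angle. Porod \cite{Por1,Por2} treated random real, complex and quaternionic reflections. Hough and Jiang \cite{HJ} proved Rosenthal's conjecture by a saddle point analysis of the characters of planar rotations. They also allowed random angles, and found that the total variation and $L^2$ mixing times may then differ. For a planar rotation we have $\ell\sim2(1-\cos\theta)/N$, so Corollary~\ref{cor:cutoff} and Theorem~\ref{thm:mixture} recover their cutoff times for fixed angles and, in total variation, for random angles. In continuous time, M\'eliot \cite{Mel} proved cutoff for Brownian motion on the classical groups.

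Exponential character bounds for unitary matrices with well spread eigenvalues appear in the work of Avni, Glazer and Larsen \cite{AGL} on word maps. Locating a cutoff requires the exact exponent, including for elements close to the centre. We know of no earlier bound of that precision for general elements, and of no earlier cutoff theorem for general classes.

The model for our results is the work of Olesker-Taylor, Teyssier and Th\'evenin \cite{OTT}. They proved that $|\chi^\lambda(\sigma)|\le d_\lambda^{-\ln(n/f)/\ln n}$ for permutations $\sigma\in\mathfrak S_n$ with $f\ge\delta n$ fixed points and $n\ge n_0(\delta)$. Since $f$ is the trace of a permutation matrix, Theorem~\ref{thm:char} is the counterpart of their bound for the classical groups. Cutoff profiles on $\mathfrak S_n$ were found by Teyssier \cite{Tey20,Tey26}, and Section~\ref{s:cutoff} uses his method of truncating the Fourier expansion.

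\subsection{General strategy}

The proof has two steps. The first is to expand the character so that the contribution of the trace is isolated and survives the triangle inequality. The second, as in \cite{OTT}, is to slice the Young diagram, and to compare character and dimension slice by slice. The exact constant then matters on one slice only, and rough estimates suffice on the others.

In \cite{OTT} the analogous expansion is the iterated branching rule, and it is estimated with the Naruse hook length formula and the Larsen--Shalev bounds. A matrix need not fix any vector, so these tools have to be replaced. We write the character as the average, over the conjugacy class, of a product of principal minors, with one minor for each column of the diagram. We then take absolute values and peel off the columns one at a time.

Each step is controlled by an integration by parts on the group, in the manner of the loop equations of random matrix theory. The main new point is that the columns come in decreasing order of height. Because of this, the columns already treated perturb the next one by an amount that does not depend on their heights (Lemma~\ref{lem:interaction}).

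\subsection{Notation}

We write $V=\mathbb C^N$ and $m=\lfloor N/2\rfloor$, and always assume $N\ge16$. Matrices carry the real inner product $\langle A,B\rangle=\re\tr(AB^*)$ and the associated Hilbert--Schmidt norm $\|\cdot\|$. Projections are orthogonal, $P^\perp=I-P$, and $P\le R$ means that the range of $P$ lies in that of $R$. For the element $g$ under study we set
\[
\tau=\frac{\tr g}N,\qquad \rho=|\tau|,\qquad \gamma=1-\rho^2 .
\]
Note that $\gamma\le2\ell(g)$. The number of standard tableaux of a Young diagram $\mu$ is $f^\mu$.

\section{Preliminaries}

For the standard facts on representations used here, see \cite{FH}.

\subsection{Representations and diagrams}

For $\SU(N)$, normalize the highest weight $\lambda_1\ge\dots\ge\lambda_N$ by $\lambda_{m+1}=0$. It is then encoded by the two diagrams $\mu=(\lambda_1,\dots,\lambda_m)$ and $\nu=(-\lambda_N,\dots,-\lambda_{m+2})$.

In the real cases, set $\mu=(\lambda_1,\dots,\lambda_m)$ and $\nu=\emptyset$. For $\SO(2m)$ the coordinate $\lambda_m$ may be negative. Conjugation by a reflection changes its sign and preserves dimensions and traces, so we assume $\lambda_m\ge0$ when proving bounds.

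The \emph{columns} and \emph{boxes} of $\lambda$ are those of $\mu$ together with those of $\nu$. All columns have height at most $N/2$. We write $p=|\mu|$ and $q=|\nu|$, and call $r=p+q$ the \emph{level}. For bounded level, the Weyl dimension formula gives
\begin{equation}\label{eq:lowdim}
d_\lambda=(1+o(1))\,\frac{f^\mu f^\nu}{p!\,q!}\,N^r\qquad(N\to\infty).
\end{equation}
If the $c$-th column of $\mu$ or of $\nu$ has height $k$, we say that this column, and each of its boxes, has \emph{depth} $s=\max(c,k)$.

\subsection{Characters as averages of minors}

Let $e_1,\dots,e_N$ be an orthonormal basis of weight vectors of $V$, in the standard order. To a column of $\mu$ of height $k$ we attach the projection onto the span of $e_1,\dots,e_k$. To a column of $\nu$ of height $k$ we attach the projection onto the span of $e_{N-k+1},\dots,e_N$. Projections coming from $\mu$ are orthogonal to those coming from $\nu$.

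The vector $e_1\wedge\dots\wedge e_k$ is a highest weight vector of $\Lambda^kV$, and $\bar e_{N-k+1}\wedge\dots\wedge\bar e_N$ is one of $\Lambda^k\bar V$. The tensor product of these vectors over all columns is a unit highest weight vector of weight $\lambda$. By Schur's lemma, averaging its diagonal matrix coefficient over a conjugacy class gives $\chi^\lambda$. This is the classical formula
\begin{equation}\label{eq:minors}
\chi^\lambda(g)=\int_G\Psi_\lambda(u^{-1}gu)\,du,\qquad
\Psi_\lambda(h)=\prod_{P\text{ from }\mu}\det(PhP)\prod_{P\text{ from }\nu}\overline{\det(PhP)},
\end{equation}
where each determinant is taken on the range of $P$.

\subsection{Integration by parts}

In the real cases, let $A^\vee$ be the transpose of $A$ with respect to the invariant bilinear form. The map $A\mapsto A^\vee$ is linear, reverses products, preserves traces and commutes with $A\mapsto A^*$. We have $g^\vee=g^*$ for $g\in G$. The span of $e_1,\dots,e_m$ is isotropic. Hence the projections attached to columns, and their conjugates under $G$, satisfy $PP^\vee=P^\vee P=0$.

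Let $K=G$ in the real cases, and $K=\mathrm U(N)$ if $G=\SU(N)$. The integral in \eqref{eq:minors} may be taken over $K$. Let $(X_\alpha)$ be an orthonormal basis of the Lie algebra of $K$. The standard Casimir identities read
\begin{equation}\label{eq:casimir}
\frac2\beta\sum_\alpha X_\alpha AX_\alpha=-\tr(A)I+\epsilon A^\vee,
\end{equation}
with $\epsilon=0,1,-1$ for $\SU,\SO,\Sp$ respectively. Let $\partial_\alpha$ be the derivative along $u\mapsto e^{xX_\alpha}u$ at $x=0$. For smooth real functions on $K$, put
\[
\cL F=\frac2\beta\sum_\alpha\partial_\alpha^2F,\qquad \cE(F,H)=\frac2\beta\sum_\alpha\partial_\alpha F\,\partial_\alpha H .
\]
The invariance of Haar measure gives
\begin{equation}\label{eq:ibp}
\int_K(\cL F)\,e^{-H}\,du=\int_K\cE(F,H)\,e^{-H}\,du .
\end{equation}

\subsection{Bounds on dimensions}

\begin{lemma}\label{lem:dim}
We have $d_\lambda\le\prod(1+11N/s)$, where the product is over the boxes of $\lambda$ and $s$ is the depth of the box.
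\end{lemma}

\begin{proof}
The representation $\lambda$ embeds in the product of Schur modules $S_\mu V\otimes S_\nu\bar V$, so it suffices to bound $\dim S_\mu V$. Let $k_c$ be the column heights of $\mu$, and let $D$ be the side of its Durfee square. The $c$-th column has depth $k_c$ if $c\le D$, and depth $c$ if $c>D$. By Pieri's rule, $S_\mu V$ embeds in
\[
\bigotimes_{c\le D}\Lambda^{k_c}V\otimes\bigotimes_{i\le D}\mathrm{Sym}^{\mu_i-D}V .
\]
The first factors have dimension at most $(eN/k_c)^{k_c}$, and
\[
\dim\mathrm{Sym}^{\mu_i-D}V\le\prod_{D<c\le\mu_i}\Big(1+\frac N{c-D}\Big).
\]
For $c>2D$, the term of index $c$ is at most $1+2N/c$. For $D<c\le2D$ it is at most $\frac c{c-D}(1+N/c)$, and $\prod_{D<c\le2D}\frac c{c-D}=\binom{2D}D\le4^D$. These extra factors contribute at most $4^{D^2}$ in total. We charge a factor $4$ to each box of the Durfee square, and conclude since $4e<11$.
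\end{proof}

The next bound on the Witten zeta function is of a well-known type. We include a proof, based on a convexity argument as in \cite{HS}.

\begin{lemma}\label{lem:zeta}
For every fixed $x>0$, we have $\sum_{\lambda\text{ nontrivial}}d_\lambda^{-x}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $m_j\ge0$ be the coordinates of $\lambda$ on the fundamental weights, and let $n_j(\alpha)$ be those of a positive coroot $\alpha$ on the simple coroots. The Weyl dimension formula and the AM--GM inequality give
\[
d_\lambda=\prod_\alpha\frac{\sum_jn_j(\alpha)(1+m_j)}{\sum_jn_j(\alpha)}\ge\prod_j(1+m_j)^{v_j},\qquad v_j=\sum_\alpha\frac{n_j(\alpha)}{\sum_in_i(\alpha)}.
\]
The Dynkin diagram is the union of at most two paths with $L\ge m-1$ vertices each. The sum of the simple coroots along any subpath is a coroot. For $h\le L/2$, a vertex in position $i$ from the nearer end lies on $\min(h,i)$ subpaths with $h$ vertices. For such a vertex,
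\[
v_j\ge\sum_{h\le L/2}\frac{\min(h,i)}h\ge\max\big(\ln(L/2),\,i-1\big).
\]
By dominated convergence, $\sum_j2^{-xv_j}\to0$. Since $\sum_{n\ge2}n^{-y}\le3\cdot2^{-y}$ for $y\ge2$, we obtain, for large $N$, $\sum_\lambda d_\lambda^{-x}\le\prod_j(1+3\cdot2^{-xv_j})\to1$.
\end{proof}

\section{Bounds for representations of any level}

Fix $g\in G$. For a projection $P$ of rank $k$, define its \emph{leakage}
\[
Q_P=k-\|PgP\|^2=\|P^\perp gP\|^2=\|PgP^\perp\|^2 .
\]
The three expressions agree because $g$ is unitary. In this section, a projection $P_0$ attached to a column is always replaced by $P=uP_0u^{-1}$, with the same $u\in K$ for all columns. Thus $Q_P$ is a function on $K$, and $\partial_\alpha P=[X_\alpha,P]$.

\subsection{The drift of one column}

\begin{lemma}\label{lem:drift}
For a column of height $k$, we have everywhere on $K$
\[
\cL Q_P\ge2k(N-8)\gamma-(2N+4k+20)\,Q_P .
\]
\end{lemma}

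\begin{proof}
Write $Q=Q_P$, $B=PgP$, and $F=\|B\|^2=\tr(PgPg^*)$. Set
\[
x=\frac{\tr(Pg)}k,\qquad y=\frac{\tr(P^\perp g)}{N-k},\qquad D=1-\re(x\bar y).
\]
Then $|x|,|y|\le1$ and
\begin{equation}\label{eq:D}
2D=(1-|x|^2)+(1-|y|^2)+|x-y|^2 .
\end{equation}

\emph{Step 1: an exact formula.} Expand the commutators and apply \eqref{eq:casimir}. Using $PP^\vee=P^\vee P=0$ and $g^\vee=g^*$ in the real cases, we get
\begin{align*}
\frac2\beta\sum_\alpha[X_\alpha,[X_\alpha,P]]&=-2NP+2kI+2\epsilon(P-P^\vee),\\
\frac2\beta\sum_\alpha[X_\alpha,P]\,g\,[X_\alpha,P]&=\tr(Pg)P^\perp+\tr(P^\perp g)P-\epsilon\,(P^\vee g^*P^\vee+Pg^*P).
\end{align*}
By the Leibniz rule,
\[
\partial_\alpha^2F=\tr\big(\partial_\alpha^2P\,(gPg^*+g^*Pg)\big)+2\tr(\partial_\alpha P\,g\,\partial_\alpha P\,g^*).
\]
Also $\tr(P^\vee g^*P^\vee g^*)=\tr(B^2)$. It follows that
\[
\cL F=-4NF+4k^2+4k(N-k)\re(x\bar y)+\epsilon\big(4F-4\re\tr(B^2)-2\|P^\vee gP\|^2-2\|PgP^\vee\|^2\big).
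\]
Put $B_1=(B+B^*)/2$ and $B_2=(B-B^*)/(2i)$. Then $F-\re\tr(B^2)=2\|B_2\|^2$, and so
\begin{equation}\label{eq:exact}
\cL Q=4k(N-k)D-4NQ-\epsilon\big(8\|B_2\|^2-2\|P^\vee gP\|^2-2\|PgP^\vee\|^2\big).
\end{equation}

\emph{Step 2: the last term.} This term is present only in the real cases. There $P^\vee\le P^\perp$, so $\|P^\vee gP\|^2$ and $\|PgP^\vee\|^2$ are at most $Q$. Also $\tr g$ is real, so $\im x$ and $\im y$ have opposite signs, and $|\im x|\le|x-y|$. Hence, by \eqref{eq:D},
\[
\|B_2\|^2=\|B\|^2-\|B_1\|^2\le k-k(\re x)^2\le k\big(1-|x|^2+|x-y|^2\big)\le2kD .
\]
Since $k\le N/2$, in all three cases \eqref{eq:exact} gives
\begin{equation}\label{eq:step2}
\cL Q\ge\Big(1-\frac8N\Big)\,4k(N-k)D-4(N+1)Q .
\end{equation}

\emph{Step 3: the main term.} Let $\eta=k/N\le1/2$. From $\tau=\eta x+(1-\eta)y$ we get
\[
\gamma=\eta(1-|x|^2)+(1-\eta)(1-|y|^2)+\eta(1-\eta)|x-y|^2 .
\]
Comparing with \eqref{eq:D} yields $2(1-\eta)D\ge\gamma+(1-2\eta)(1-|x|^2)$. By Cauchy--Schwarz $k|x|^2\le\|B\|^2$, that is, $k(1-|x|^2)\ge Q$. Therefore
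\[
4k(N-k)D\ge2kN\gamma+2(N-2k)Q .
\]
Inserting this in \eqref{eq:step2} proves the lemma.
\end{proof}

\subsection{The interaction between two columns}

\begin{lemma}\label{lem:interaction}
Let $P$ and $R$ be attached to columns of $\lambda$. Assume that $P\le R$, or that $G=\SU(N)$ and $PR=0$. Then $\cE(Q_P,Q_R)\le16\,Q_P$.
\end{lemma}

\begin{proof}
For any projection $R$, let $S_R=gRg^*+g^*Rg$ and $A_R=[R,S_R]$. The matrix $A_R$ is skew-Hermitian, $A_{R^\perp}=A_R$, and $\partial_\alpha Q_R=\langle X_\alpha,A_R\rangle$.

For $\SU(N)$ this gives $\cE(Q_P,Q_R)=\langle A_P,A_R\rangle$. In the real cases, the orthogonal projection of $A_R$ onto the Lie algebra is $\frac12(A_R-A_R^\vee)=\frac12(A_R+A_{R^\vee})$. Thus
\[
\cE(Q_P,Q_R)=\langle A_P,A_R\rangle+\langle A_P,A_{R^\vee}\rangle,
\]
and $P\le R$ implies $P\le(R^\vee)^\perp$. Since $A_{R^\perp}=A_R$, in all cases it is enough to show that $\langle A_P,A_R\rangle\le8Q_P$ for every projection $R\ge P$.

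For such $R$ we have $PA_R=PS_RR^\perp$. As $PR^\perp=0$,
\[
\|PgRg^*R^\perp\|=\|PgR^\perp g^*R^\perp\|\le\|PgR^\perp\|\le\|PgP^\perp\|=\sqrt{Q_P}.
\]
The same holds with $g$ and $g^*$ exchanged. Hence $\|PA_R\|\le2\sqrt{Q_P}$, and this applies in particular to $R=P$. Finally, $A_P$ has only off-diagonal blocks with respect to $P$, and both $A_P$ and $A_R$ are skew-Hermitian. So
\[
\langle A_P,A_R\rangle=2\langle PA_PP^\perp,PA_RP^\perp\rangle\le2\|PA_P\|\,\|PA_R\|\le8Q_P .\qedhere
\]
\end{proof}

\subsection{Peeling the columns}

For $s\ge1$, set $\delta(s)=60\big(\sqrt{s/N}+s/N\big)$.

\begin{theorem}\label{thm:columns}
For all $N\ge16$, $g\in G$ and $\lambda$,
\[
|\chi^\lambda(g)|\le\prod\Big(\frac{\rho^2+\delta(s)}{1+\delta(s)}\Big)^{1/2},
\]
where the product is over the boxes of $\lambda$ and $s$ is the depth of the box.
\end{theorem}

\begin{proof}
List the columns of $\mu$ and $\nu$ together, by weakly increasing index. Let the $j$-th one have index $c_j$, height $k_j$, depth $s_j$, projection $P_j$ and leakage $Q_j$. For $i\le j$, either $P_j\le P_i$, or the two columns come from different diagrams and $P_jP_i=0$. Set
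\[
w_j=\frac{1+\delta(s_j)}{\rho^2+\delta(s_j)},\qquad\text{so that}\qquad w_j\le1+\frac1{\delta(c_j)}\quad\text{and}\quad\frac{w_j\gamma}{1+\delta(s_j)}=w_j-1 .
\]
By the AM--GM inequality for singular values, and the inequality $x\le w^{-1}e^{wx-1}$,
\[
|\det(P_jgP_j)|^2\le(1-Q_j/k_j)^{k_j}\le w_j^{-k_j}\exp\big(k_j(w_j-1)-w_jQ_j\big).
\]
Let $H_j=\frac12\sum_{i\le j}w_iQ_i$ and $Z_j=\int_Ke^{-H_j}du$, with $Z_0=1$. By \eqref{eq:minors}, the theorem follows once we show that for each $j$,
\begin{equation}\label{eq:ratio}
Z_j\le Z_{j-1}\exp\big(-k_j(w_j-1)/2\big).
\end{equation}

Fix $j$, and drop this subscript from $c,k,s,w,Q$. For $x\in[0,1]$ let $H=H_{j-1}+\frac{xw}2Q$. Let $M(x)$ be the mean of $Q$ under the probability measure proportional to $e^{-H}du$. Then
\begin{equation}\label{eq:interp}
\ln\frac{Z_j}{Z_{j-1}}=-\frac w2\int_0^1M(x)\,dx .
\end{equation}
There are at most two columns of each index, so
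\[
W:=\frac12\sum_{i\le j}w_i\le\sum_{c'=1}^c\Big(1+\frac1{60}\sqrt{N/c'}\Big)\le s+\frac{\sqrt{Ns}}{30}.
\]
Lemma~\ref{lem:interaction} gives $\cE(Q,H)\le16WQ$. Combining this with \eqref{eq:ibp} and Lemma~\ref{lem:drift}, we get
\[
2k(N-8)\gamma\le(2N+4k+20+16W)\,M(x).
\]
Since $N-8\ge N/2$ and $1\le k\le s$,
\[
\frac{2N+4k+20+16W}{2(N-8)}=1+\frac{18+2k+8W}{N-8}\le1+\frac{56s}N+\frac{16}{30}\sqrt{\frac sN}\le1+\delta(s).
\]
Hence $wM(x)\ge wk\gamma/(1+\delta(s))=k(w-1)$. Together with \eqref{eq:interp}, this proves \eqref{eq:ratio}.
\end{proof}

\section{Bounds for low-level representations}

The profile requires asymptotics of the characters of bounded level, with an error that vanishes as $g$ approaches the centre.

\begin{lemma}\label{lem:low}
For each $r$ there is a constant $C_r$ such that, for all $g\in G$ and all $\lambda$ of level $r<m$,
\[
|\chi^\lambda(g)-\tau^p\bar\tau^q|\le C_r\,\gamma/N .
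\]
\end{lemma}

\begin{proof}
Let $h=u^{-1}gu$, with $u$ Haar distributed. By Schur's lemma, $\bbE h=\tau I$. Under conjugation by $G$, the traceless complex matrices form one irreducible representation, or the sum of two inequivalent ones. Each has dimension at least $N^2/3$. As $\|g-\tau I\|^2=N\gamma$, the Schur orthogonality relations give
\[
\bbE|h_{ij}-\tau\delta_{ij}|^2\le3\gamma/N\qquad\text{for all }i,j.
\]
The function $\Psi_\lambda$ is a polynomial in at most $2r^2$ entries of $h$ and their conjugates. Its second derivatives are bounded in terms of $r$ when these entries have modulus at most $1$, and $\Psi_\lambda(\tau I)=\tau^p\bar\tau^q$. Expand it to first order at $\tau I$. The linear term has mean zero, and the remainder has mean $O_r(\gamma/N)$. We conclude by \eqref{eq:minors}.
\end{proof}

\section{Slicing and unified character bounds}

Call a box \emph{inner} if its depth is at most $\sqrt N$, and \emph{outer} otherwise. Define
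\[
a=\#\{\text{inner boxes}\},\qquad b=\sum_{\text{outer boxes}}\ln\Big(1+\frac{11N}s\Big),\qquad
\Xi(\lambda)=a\,(\ln N-N^{-1/8})+\frac32\,b .
\]
Inner boxes will be estimated with the exact constant, and outer boxes with room to spare.

We now fix $c_0$. As a function of $x=N/s\in(0,\infty)$, the ratio
\[
\frac{\ln\big(1+1/(4\delta(s))\big)}{\ln(1+11N/s)}
\]
is continuous and positive, with positive limits at $0$ and at $\infty$. We choose $c_0\in(0,1/20]$ such that this ratio is always at least $3c_0$.

\subsection{The character side}

\begin{proposition}\label{prop:Xi}
For $N$ large enough, $|\chi^\lambda(g)|\le e^{-\kappa(g)\,\Xi(\lambda)}$ for all $g$ and $\lambda$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:columns}, a box of depth $s$ contributes a factor $e^{-\phi_s(\ell(g))}$, where
\[
\phi_s(\ell)=\frac12\ln\frac{1+\delta(s)}{e^{-2\ell}+\delta(s)} .
\]
This function of $\ell$ is increasing and concave, and vanishes at $0$. Therefore
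\[
\phi_s(\ell(g))\ge\kappa(g)\,\psi_s,\qquad\text{where}\quad\psi_s=\phi_s(c_0\ln N)/c_0 .
\]
Put $\eta=N^{-2c_0}\ge N^{-1/10}$. We have
\begin{equation}\label{eq:psi}
\psi_s\ge\frac1{2c_0}\ln\frac1{\eta+\delta(s)}\ge\ln N-\frac{\delta(s)}{2c_0\eta}.
\end{equation}
We distinguish three cases, with $N$ large.

If $s\le\sqrt N$, then $\delta(s)/\eta\le120N^{-3/20}$, and \eqref{eq:psi} gives $\psi_s\ge\ln N-N^{-1/8}$.

If $s>\sqrt N$ and $\delta(s)\le\eta$, then \eqref{eq:psi} gives
\[
\psi_s\ge\ln N-\frac1{2c_0}\ge\frac32\ln(1+11\sqrt N)\ge\frac32\ln(1+11N/s).
\]

If $s>\sqrt N$ and $\delta(s)>\eta$, we use $\eta\le1/2$ and the choice of $c_0$ to get
\[
\psi_s=\frac1{2c_0}\ln\Big(1+\frac{1-\eta}{\eta+\delta(s)}\Big)\ge\frac1{2c_0}\ln\Big(1+\frac1{4\delta(s)}\Big)\ge\frac32\ln(1+11N/s).
\]
Summing over the boxes finishes the proof.
\end{proof}

\subsection{The dimension side}

\begin{proposition}\label{prop:slack}
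Fix $A\ge0$. For $N$ large enough, the following holds for every $\theta\ge1-A/\ln N$ and every nontrivial $\lambda$.
\begin{enumerate}
\item[(a)] If $\lambda$ has an outer box, then $d_\lambda e^{-\theta\,\Xi(\lambda)}\le d_\lambda^{-1/20}$.
\item[(b)] If $\lambda$ has level $r$ and no outer box, then $d_\lambda e^{-\theta\,\Xi(\lambda)}\le(e^{A+5}/\sqrt r)^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
At most $2y^2$ boxes have depth at most $y$. So the $j$-th smallest depth is at least $\sqrt{j/2}$, and the sum of $\ln s$ over the inner boxes is at least $\frac12a\ln a-a$. As $1+11N/s\le12N/s$ for inner boxes, Lemma~\ref{lem:dim} gives
\begin{equation}\label{eq:dimab}
\ln d_\lambda\le a\ln N-\tfrac12a\ln a+4a+b .
\end{equation}
For large $N$ we have $\theta\,\Xi(\lambda)\ge a(\ln N-A-1)+\frac54b$. Hence
\begin{equation}\label{eq:slack}
\theta\,\Xi(\lambda)-\ln d_\lambda\ge\tfrac12a\ln a-(A+5)a+\tfrac14b .
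\end{equation}
This proves (b), where $a=r$ and $b=0$.

For (a), suppose first that $a\ge\lfloor\sqrt N\rfloor$. For large $N$, the right side of \eqref{eq:slack} is then at least $\frac15(a\ln N+b)$, which is at least $\frac15\ln d_\lambda$ by \eqref{eq:dimab}.

Suppose now that $a<\lfloor\sqrt N\rfloor$, and consider a diagram containing an outer box. Its first column has height $k>\sqrt N$. Indeed, otherwise the outer box would lie in a column of index larger than $\sqrt N$, and the first $\lfloor\sqrt N\rfloor$ columns would be nonempty and inner. Therefore
\[
b\ge k\ln(1+11N/k)\ge\sqrt N\ln(1+11\sqrt N)\ge\tfrac12a\ln N .
\]
For large $N$, the right side of \eqref{eq:slack} is at least $b/5$, while \eqref{eq:dimab} gives $\ln d_\lambda\le4b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
By Proposition~\ref{prop:Xi}, the bound holds whenever $\Xi(\lambda)\ge\ln d_\lambda$. By Proposition~\ref{prop:slack} with $A=0$ and $\theta=1$, this is the case if $\lambda$ has an outer box or has level $r\ge e^{10}$.

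Let $r<e^{10}$. For large $N$ all boxes are inner, and $\Xi(\lambda)=r\ln N-o(1)$. If $p\ge2$ or $q\ge2$, then $f^\mu f^\nu/(p!\,q!)\le1/2$, so $\Xi(\lambda)\ge\ln d_\lambda$ by \eqref{eq:lowdim}.

There remain the trivial representation, $V$, $\bar V$, and the adjoint representation of $\SU(N)$. For $V$ and $\bar V$ we have $|\chi^\lambda(g)|=\rho\le N^{-\kappa(g)}$. For the adjoint representation,
\[
|\chi^\lambda(g)|=\frac{|N^2\rho^2-1|}{N^2-1}\le\max\Big(\rho^2,\frac1{N^2-1}\Big)\le(N^2-1)^{-\kappa(g)} .\qedhere
\]
\end{proof}

\section{Cutoff for conjugacy invariant random walks}\label{s:cutoff}

\subsection{Products of conjugacy classes}

Let $g_1,\dots,g_t\in G$, and let $X$ be the product of independent uniform conjugates of these elements. Put $\widehat\chi_\lambda=\bbE\,\chi^\lambda(X)=\prod_i\chi^\lambda(g_i)$. By the Peter--Weyl theorem, the distances from the law of $X$ to Haar measure satisfy
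\begin{equation}\label{eq:plancherel}
4\,\dtv^2\le\dL^2=\sum_{\lambda\text{ nontrivial}}d_\lambda^2\,|\widehat\chi_\lambda|^2 .
\end{equation}
When the sum is finite, $X$ has density $f=\sum_\lambda d_\lambda\overline{\widehat\chi_\lambda}\ch^\lambda$. We prove the following extension of Theorem~\ref{thm:profile} to products of different classes.

\begin{theorem}\label{thm:products}
Let $t$ and $g_1,\dots,g_t$ depend on $N$, with $\max_i\ell(g_i)=o(\ln N)$. Set $z=N\prod_i(\tr g_i/N)$, and assume that $|z|\to z_0\in[0,\infty]$. Then
\[
\dtv\to\erf\big(z_0\sqrt{\beta/8}\big)\qquad\text{and}\qquad\dL^2\to e^{\beta z_0^2}-1 .
\]
If $z_0=\infty$, then moreover $|\tr X|\ge|z|/2$ with probability tending to $1$.
\end{theorem}

\begin{proof}
We have $\sum_i\ell(g_i)=\ln(N/|z|)$. So for large $N$,
\[
\theta:=\sum_i\kappa(g_i)=1-\frac{\ln|z|}{\ln N}.
\]

\emph{Step 1: bounded levels.} Fix $(\mu,\nu)$, of level $r\ge1$. Since $\rho(g_i)^{-r}=N^{o(1)}$ and $\gamma\le2\ell$, Lemma~\ref{lem:low} gives
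\[
\widehat\chi_\lambda=N^{-r}z^p\bar z^q\prod_i\big(1+O(\ell(g_i)N^{-1/2})\big).
\]
If $z_0>0$ then $\sum_i\ell(g_i)=O(\ln N)$, so the product tends to $1$. By \eqref{eq:lowdim},
\begin{equation}\label{eq:coeff}
d_\lambda\widehat\chi_\lambda=(1+o(1))\,\frac{f^\mu f^\nu}{p!\,q!}\,z^p\bar z^q\qquad\text{if }z_0>0 .
\end{equation}
If $z_0=0$, then Theorem~\ref{thm:char} and $d_\lambda\ge N$ give $d_\lambda|\widehat\chi_\lambda|\le d_\lambda^{1-\theta}\le|z|\to0$.

\emph{Step 2: the case $z_0=\infty$.} We have $\bbE\tr X=z$, so $\dL\ge|z|\to\infty$. The representation $V\otimes\bar V$ is the sum of the trivial representation and of at most two representations of level $2$, of total dimension $N^2-1$. By Step 1,
\[
\bbE|\tr X|^2\le1+(1+o(1))|z|^2 .
\]
Thus $\tr X$ has variance $o(|z|^2)$, and Chebyshev's inequality gives the last claim of the theorem. Under Haar measure $|\tr|^2$ has mean $1$, so $\dtv\to1$.

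\emph{Step 3: high levels.} From now on $z_0<\infty$. Then $\theta\ge1-A/\ln N$ for some fixed $A\ge0$, and $|\widehat\chi_\lambda|\le e^{-\theta\,\Xi(\lambda)}$ by Proposition~\ref{prop:Xi}. There are at most $4^r$ representations of level $r$ without outer boxes. Proposition~\ref{prop:slack} therefore gives, for each $R$,
\[
\sum_{\text{level}>R}d_\lambda^2|\widehat\chi_\lambda|^2\le\sum_{\lambda\text{ nontrivial}}d_\lambda^{-1/10}+\sum_{r>R}\Big(\frac{4e^{2A+10}}r\Big)^r .
\]
By Lemma~\ref{lem:zeta},
\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\limsup_{N\to\infty}\sum_{\text{level}>R}d_\lambda^2|\widehat\chi_\lambda|^2=0 .
\end{equation}
Since $\sum_{|\mu|=p}(f^\mu)^2=p!$, Step 1 and \eqref{eq:tail} show that $\dL^2\to e^{\beta z_0^2}-1$. This also settles total variation when $z_0=0$.

\emph{Step 4: total variation for $0<z_0<\infty$.} Passing to a subsequence, we may assume that $z$ converges to some $\zeta$, which is real in the real cases. Let $Y$ be the trace of a Haar element of $G$, and evaluate all characters at this element. Put
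\[
h_{p,q}=\sum_{|\mu|=p,\ |\nu|=q}f^\mu f^\nu\ch^{(\mu,\nu)},
\]
and write $h_p=h_{p,0}$ in the real cases.

At bounded level and for large $N$, tensoring with $V$ acts as follows. In the real cases it adds a box to $\mu$ or removes one. For $\SU(N)$ it adds a box to $\mu$ or removes one from $\nu$, and symmetrically for $\bar V$. The sum of $f^{\mu'}$ over the diagrams $\mu'$ obtained from $\mu$ by removing a box is $f^\mu$. The sum over those obtained by adding a box is $(|\mu|+1)f^\mu$. Hence
\[
Yh_p=h_{p+1}+p\,h_{p-1}
\]
in the real cases, and
\[
Yh_{p,q}=h_{p+1,q}+q\,h_{p,q-1},\qquad\bar Yh_{p,q}=h_{p,q+1}+p\,h_{p-1,q}
\]
for $\SU(N)$. So these functions are the real and complex Hermite polynomials in $Y$, with exponential generating functions $e^{xY-x^2/2}$ and $e^{xY+y\bar Y-xy}$. All but the constant one have mean zero. It follows that, for large $N$, each moment of $Y$ equals that of a standard real or complex Gaussian variable $\mathcal N$ with $\bbE|\mathcal N|^2=1$, as was shown in \cite{DS94}.

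By \eqref{eq:coeff}, the part of the density $f$ of level at most $R$ differs by $o(1)$ in $L^2$ from
\[
\Phi_R(Y)=\sum_{p+q\le R}\frac{\bar\zeta^{\,p}\zeta^q}{p!\,q!}\,h_{p,q},
\]
where $q=0$ in the real cases. The polynomial $\Phi_R$ does not depend on $N$, so the convergence of moments gives $\bbE|\Phi_R(Y)-1|\to\bbE|\Phi_R(\mathcal N)-1|$. As $R\to\infty$, the variable $\Phi_R(\mathcal N)$ converges in $L^2$ to
\[
\Phi(\mathcal N)=\exp\big(\beta\re(\bar\zeta\mathcal N)-\beta|\zeta|^2/2\big).
\]
The function $\Phi$ is the density of the law of $\mathcal N+\zeta$ with respect to that of $\mathcal N$. Using \eqref{eq:tail} for the levels above $R$, we conclude that
\[
\dtv=\tfrac12\|f-1\|_1\to\tfrac12\,\bbE|\Phi(\mathcal N)-1|=\erf\big(z_0\sqrt{\beta/8}\big).\qedhere
\]
\end{proof}

\subsection{Cutoff for conjugacy classes}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
It is enough to consider sequences along which $z$ and $\ell(g)/\ln N$ converge in $[0,\infty]$. If $\ell(g)/\ln N\to0$, apply Theorem~\ref{thm:products} with all $g_i$ equal to $g$. Otherwise $\kappa(g)$ is bounded away from $0$. Since $t\to\infty$, we then have $z\to0$, and eventually $t\kappa(g)\ge2$. Theorem~\ref{thm:char}, \eqref{eq:plancherel} and Lemma~\ref{lem:zeta} give
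\begin{equation}\label{eq:fast}
4\,\dtv(g,t)^2\le\dL(g,t)^2\le\sum_{\lambda\text{ nontrivial}}d_\lambda^{-2}\to0 .
\end{equation}
This agrees with the stated formulas.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutoff}]
In (a), both times tend to infinity. We have $z\le N^{-\varepsilon}$ at the later one and $z\ge N^\varepsilon$ at the earlier one, so Theorem~\ref{thm:profile} applies. In (b), $\kappa(g)$ is bounded away from $0$, and \eqref{eq:fast} holds for any constant $t$ with $t\kappa(g)\ge2$.
\end{proof}

\subsection{Mixtures of conjugacy classes}

\begin{proof}[Proof of Theorem~\ref{thm:mixture}]
Let $T=\ln N/\bbE\,\ell(\xi)$. Then $T\ge\ln N/K_N\to\infty$. Realize the steps as $u_ig_iu_i^{-1}$, where the $g_i$ are distributed as $\xi$, the $u_i$ are Haar distributed, and all are independent. Fix $0<\varepsilon<1$, and let $t=(1\pm\varepsilon+o(1))T$. The sum $\sum_{i\le t}\ell(g_i)$ has mean $(1\pm\varepsilon+o(1))\ln N$. Its variance is at most $tK_N\bbE\,\ell(\xi)=o(\ln^2N)$.

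Condition on the $g_i$, and define $z$ as in Theorem~\ref{thm:products}. That theorem holds along arbitrary sequences, so its conclusions hold uniformly on the events below.

At the later time, $|z|\le N^{-\varepsilon/2}$ with probability tending to $1$. On this event the conditional law of $X_t$ is within $o(1)$ of Haar measure. By convexity, so is the unconditional law.

At the earlier time, $|z|\ge N^{\varepsilon/2}$ with probability tending to $1$. Hence $|\tr X_t|\ge N^{\varepsilon/2}/2$ with probability tending to $1$, while this event has Haar measure at most $4N^{-\varepsilon}$. The total variation distance therefore tends to $1$.
\end{proof}

\end{document}
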